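# Interacting Brownian motions for the zeros of the planar Gaussian analytic function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the interacting Brownian motions whose equilibrium state is the zero set of the planar Gaussian analytic function, and we find the stochastic equation they satisfy. We prove that no tagged particle is a semimartingale, although the difference of any two is. We also prove that each tagged particle converges under diffusive scaling to a non-degenerate Brownian motion.

## 1 Introduction

The interacting Brownian motions (IBMs) of a random point field $\mu$ are infinitely many particles, each driven by its own Brownian noise, with a drift that makes $\mu$ reversible. One expects them to solve

$$dX^i_t=dB^i_t+\tfrac12\,\mathsf d^\mu\Big(X^i_t,\sum_{j\ne i}\delta_{X^j_t}\Big)dt\qquad(i\in\mathbb N),\tag{1.1}$$

where $\mathsf d^\mu$, the logarithmic derivative of $\mu$, is the force on one particle.

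Lang [9] solved (1.1) for smooth potentials of finite range. Unlabeled diffusions for singular potentials were built from Dirichlet forms in [12] and [1]. In [15] Osada showed that finitely many tagged particles, together with the remaining unlabeled ones, again form the diffusion of an explicit Dirichlet form. The same holds for the environment seen from a particle. This led to the solution of (1.1) for the Ginibre field [16], [19], and recently for Coulomb fields in all dimensions $d\ge2$ and at all temperatures [18]. For the Ginibre dynamics the spectral gap is now known as well [20].

In this paper $\mu$ is the law of the zero set of the planar Gaussian analytic function (GAF)

$$f(z)=\sum_{n\ge0}\xi_ne_n(z),\qquad e_n(z)=z^n/\sqrt{n!},\tag{1.2}$$

where the $\xi_n$ are independent standard complex Gaussian variables. This field and the Ginibre field are the two basic models of repelling points in the plane [7]. The theory of (1.1) does not reach it. Ghosh and Peres [6] proved that the zeros outside a disc determine both the number and the sum of the zeros inside. The conditional laws are therefore singular, only an approximate Gibbs property is available [5], and $\mathsf d^\mu$ does not exist (Remark 2.1).

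One can move the zeros by letting the $\xi_n$ perform Ornstein–Uhlenbeck motions [7]. This does not give IBMs, because the noises of the zeros are then correlated and of random size. To our recollection, Osada has asked for the equation of the IBMs of $\mu$, and has announced in lectures that the unlabeled form is closable. We have not located a written source, and we claim no priority for that assertion.

Our first aim is to construct these IBMs and find their equation (Theorems 2.2 and 2.3). The particles are Coulomb charges in the neutralizing background $\pi^{-1}|f(y)|^2e^{-|y|^2}$, which they themselves determine. The force diverges at large distances, but its time integral converges. The resulting drift has size $t\sqrt{\log(1/t)}$ at small times and has infinite variation (Theorem 2.4). So the particles solve no equation of the form (1.1), whatever the coefficient.

Our second aim is the large time behavior. Invariance principles for tagged particles go back to [8], [2] and [13]. Non-degeneracy of the limit is a separate problem, settled for hard core potentials in [14]. In [17] Osada asserts that the limit degenerates for the Ginibre field and attributes this to rigidity, and [18] conjectures the same for planar Coulomb fields. We neither use nor examine those statements. We prove that for the GAF zeros, which are more rigid than the Ginibre field, the limit is non-degenerate (Theorem 2.5).

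The idea we take from [15] is to treat a tagged particle as a coordinate function of a labeled Dirichlet space. This requires closability but no drift. We then write the environment space in the coordinates $\xi_n$ and construct two vector fields on it. The first moves the tagged zero at unit speed while the other zeros have arbitrarily small total kinetic energy. It replaces the missing logarithmic derivative. The second is a Hamiltonian field of finite energy that carries the tagged zero at non-zero mean velocity. It bounds the self-diffusion constant from below, as in Thomson's principle.

Section 2 contains the set up and the results. Section 3 describes the Palm measure in Gaussian coordinates. The equation is derived in Section 4. Small and large times are studied in Sections 5 and 6. Closability and ergodicity are proved in Section 7, using only Section 3 and Lemma 4.1.

## 2 Set up and main results

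We identify $\mathbb R^2$ with $\mathbb C$ and write $dz$ for Lebesgue measure. The gradient of a real function is then $\nabla F=2\bar\partial F$. Forms are applied to complex functions componentwise, and $C$ denotes a constant that may change from line to line.

Let $\mathfrak S$ be the space of locally finite configurations $\mathfrak s=\sum_j\delta_{s_j}$ on $\mathbb C$, with the vague topology. We put $\langle\varphi,\mathfrak s\rangle=\sum_j\varphi(s_j)$ and $\vartheta_a\mathfrak s=\sum_j\delta_{s_j-a}$.

A function $F$ on $\mathfrak S$ is *local* if it depends only on the points in some compact set. It is *smooth* if $F(\sum_{j\le m}\delta_{s_j})$ is smooth on $\mathbb C^m$ for each $m$. Let $\mathcal D_\circ$ be the space of real local smooth functions. We write $\nabla_j$ for the gradient in $s_j$ and put $D=\sum_j\nabla_j$.

The reduced Campbell measure $\nu^k$ on $\mathbb C^k\times\mathfrak S$ is defined by

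$$\int u\,d\nu^k=\int\sum_{x_1,\dots,x_k}u\Big(x,\mathfrak s-\sum_i\delta_{x_i}\Big)\mu(d\mathfrak s),$$

where the sum is over ordered $k$-tuples of distinct particles. The field $\mu$ is invariant under translations and rotations and has intensity $1/\pi$ [7]. Hence $(x,\mathfrak s)\mapsto(x,\vartheta_x\mathfrak s)$ carries $\nu^1$ to $\pi^{-1}dx\times\mu_0$, where $\mu_0$ is the reduced Palm measure. We consider the forms

$$\begin{aligned}
\mathcal E^\mu(F)&=\tfrac12\int\sum_j|\nabla_jF|^2\,d\mu,\\
\mathcal E^{\nu^k}(u)&=\tfrac12\int\Big\{\sum_{i\le k}|\nabla_{x_i}u|^2+\sum_j|\nabla_ju|^2\Big\}d\nu^k,\\
\mathcal E^Y(F)&=\tfrac12\int\Big\{|DF|^2+\sum_j|\nabla_jF|^2\Big\}d\mu_0,\\
\mathcal E^{XY}(u)&=\tfrac12\int\Big\{|\nabla_xu-Du|^2+\sum_j|\nabla_ju|^2\Big\}dx\,d\mu_0 .
\end{aligned}$$

Each is first defined on the square integrable elements of finite energy in $\mathcal D_\circ$ or $C_0^\infty\otimes\mathcal D_\circ$. We set $\mathcal E_\lambda=\mathcal E+\lambda\|\cdot\|_{L^2}^2$. Besides translation invariance, the hypotheses of [15] are the following.

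**(M.1.$k$)** $\mathcal E^{\nu^k}$ is closable on $L^2(\nu^k)$, where $\nu^0=\mu$.

**(M.2)** All correlation functions of $\mu$ are locally bounded.

**(M.3)** The configurations that are empty or have a multiple point form a set of $\mathcal E^\mu$-capacity zero.

Condition (M.2) is known. Nazarov and Sodin [11] proved that the correlation functions satisfy

$$\rho^n(z_1,\dots,z_n)\le C_n\prod_{i<j}\min\{|z_i-z_j|^2,1\}.\tag{2.1}$$

We quote Lemmas 2.1, 2.3, 5.1 and 6.1 and Theorems 2.4–2.7 of [15]. The non-explosion criterion there holds because the intensity is constant.

**Lemma 2.1** ([15]). *Assume (M.1.$k$) for all $k\ge0$, (M.2) and (M.3).*

1. *The four forms are closable. Their closures are quasi-regular Dirichlet forms associated with diffusions.*
2. *The diffusion $(\mathrm P_{\mathfrak s},\mathfrak X)$ of $\mathcal E^\mu$ is $\mu$-reversible. For $\mu$-a.e. $\mathfrak s$ its particles neither collide nor explode. Any $k$ of them, together with the configuration of the others, form the diffusion of $\mathcal E^{\nu^k}$.*
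3. *Let $X^i$ be one of the particles and put $Y^i=\sum_{j\ne i}\delta_{X^j-X^i}$. Then $(X^i,Y^i)$ is the diffusion of $\mathcal E^{XY}$, which is conservative, and $Y^i$ is the diffusion of $\mathcal E^Y$.*

**Theorem 2.2.** *The GAF zeros satisfy (M.1.$k$) for all $k\ge0$, and (M.3). The diffusions of $\mathcal E^\mu$ and $\mathcal E^Y$ are ergodic.*

We fix a measurable labeling at time zero and put $\mathrm P_\mu=\int\mathrm P_{\mathfrak s}\,\mu(d\mathfrak s)$. By reversibility and non-explosion, no particle enters from infinity, so $\mathfrak X_t=\sum_i\delta_{X^i_t}$.

The zero set $\mathfrak s$ of $f$ determines $|f|$ ([6]; see also Lemma 3.2). We can therefore define

$$\varrho(y,\mathfrak s)=\frac1\pi|f(y)|^2e^{-|y|^2},\qquad K_\varepsilon(x)=\frac{x}{|x|^2}\,e^{-\varepsilon|x|^2}.$$

**Theorem 2.3.** *For each $i$ the limit*

$$N^i_t=\lim_{\varepsilon\to0}\int_0^t\Big\{\sum_{j\ne i}K_\varepsilon(X^i_s-X^j_s)-\int K_\varepsilon(X^i_s-y)\,\varrho(y,\mathfrak X_s)\,dy\Big\}ds\tag{2.2}$$

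*exists locally uniformly in $t$, in $\mathrm P_\mu$-probability. There are independent standard planar Brownian motions $B^i$, relative to the filtration of $\mathfrak X$, such that*

$$X^i_t=X^i_0+B^i_t+N^i_t\qquad(i\in\mathbb N).\tag{2.3}$$

*Each $N^i-N^j$ is absolutely continuous, so $X^i-X^j$ is a semimartingale.*

Let $\mathbf P$ be the law of the diffusion $(X,Y)$ of $\mathcal E^{XY}$ with initial law $p(x)dx\times\mu_0$, where $p$ is a fixed positive probability density. This describes a typical particle. We write $\mathbf E$ for the expectation, and $N$ for the functional (2.2) of $X$.

**Theorem 2.4.** (1) *Under $\mathbf P$, as $t\downarrow0$, the variable $N_t/(t\sqrt{\log(1/t)})$ converges in law to a standard complex Gaussian variable, and*

$$\mathbf E|X_t-X_0|^2=2t-(1+o(1))\,t^2\log(1/t).\tag{2.4}$$

(2) *$\mathrm P_\mu$-a.s., each $N^i$ has infinite variation on every interval. For $\mu$-a.e. $\mathfrak s$, no $X^i$ is a semimartingale under $\mathrm P_{\mathfrak s}$.*

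**Theorem 2.5.** *There is a constant $\sigma\in(0,1)$ with the following property. For each $i$ and each bounded continuous function $H$ on $C([0,\infty);\mathbb C)$,*

$$\lim_{\epsilon\to0}\mathrm E_{\mathfrak s}\big[H(\epsilon X^i_{\cdot/\epsilon^2})\big]=E[H(\sigma B)]\quad\text{in $\mu$-probability},$$

*where $B$ is a standard planar Brownian motion.*

*Remark 2.1.* Suppose that $\mathsf d$ is $\nu^1$-integrable over bounded ranges of $x$, and that

$$\int\varphi(x)F(\mathfrak s)\,\mathsf d\,d\nu^1=-\int\nabla\varphi(x)F(\mathfrak s)\,d\nu^1$$

for all $\varphi\in C_0^\infty$ and all bounded $F\in\mathcal D_\circ$. The identity extends to bounded measurable $F$. By the rigidity of the sum [6], $x$ is $\nu^1$-a.e. a function of $\mathfrak s$, so $F$ may be any bounded function of $x$. Hence $\nabla\varphi=-a\varphi$ a.e., with a single function $a(x)$ for all $\varphi$, which is absurd. So $\mu$ has no logarithmic derivative. Theorem 2.4 is stronger, since it also excludes non-integrable drifts and local times.

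*Remark 2.2.* Equation (2.3) is a dynamical counterpart of the description in [3] of the zeros of random polynomials as a Coulomb gas with an extra many-body potential. We do not address the uniqueness of solutions of (2.2)–(2.3).

## 3 The Palm measure in Gaussian coordinates

We put

$$f_0=\sum_{n\ge1}\xi_ne_n,\qquad g(z)=\frac{f_0(z)}z=\sum_{n\ge0}\frac{\xi_{n+1}}{\sqrt{n+1}}\,e_n(z),\qquad\Lambda(t)=\frac{e^t-1}t.$$

The covariance of $g$ is $\Lambda(z\bar w)$. Its zeros $z_j$ are a.s. simple and non-zero. The symbols $E$ and $\|\cdot\|_p$ refer to the independent variables $\xi_n$. We put $E_0[\,\cdot\,]=E[|\xi_1|^2\,\cdot\,]$ and write $\|\cdot\|_0$ for the corresponding $L^2$-norm. Note that $\|\Psi\|_0\le C\|\Psi\|_4$.

**Lemma 3.1.** *The law of $\sum_j\delta_{z_j}$ under $E_0$ is $\mu_0$. For measurable $\Psi\ge0$,*

$$E\sum_j\frac{\Psi(z_j,g)}{|f_0'(z_j)|^2}=\int E[\Psi(z,g)\mid g(z)=0]\,\frac{dz}{\pi(e^{|z|^2}-1)}.\tag{3.1}$$

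*Proof.* Both statements are forms of the Kac–Rice formula. Write $g=\xi_1+\tilde g$. Given $\tilde g$, the point $z$ is a zero exactly when $\xi_1=-\tilde g(z)$, and the map $-\tilde g$ has Jacobian $|g'|^2$. The area formula and $f_0'(z_j)=z_jg'(z_j)$ give (3.1).

The same argument applied to $f$ and $\xi_0$ shows that the Palm law at $x$ is the law of $f$ given $f(x)=0$, weighted by $|f'(x)|^2e^{-|x|^2}$. Since $f(x+z)e^{-z\bar x-|x|^2/2}$ has the law of $f$, the first statement follows. ∎

Let $\psi\ge0$ be a smooth radial probability density supported in the unit disc. Put $\psi_R=R^{-2}\psi(\cdot/R)$ and $\kappa_R=\log|\cdot|^2-\psi_R*\log|\cdot|^2$. By Newton's theorem $\kappa_R$ vanishes for $|z|\ge R$, and $|\nabla\kappa_R(z)|\le2/|z|$. The function $e^{\kappa_R}$ is smooth. With Euler's constant $\gamma$, we set

$$U_R(y,\mathfrak s)=-\gamma+\int\kappa_R(y-z)\Big(\mathfrak s(dz)-\frac{dz}\pi\Big).$$

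**Lemma 3.2.** *Let $\tilde f$ be $f$ or $f_0$. Let $\mathfrak s$ be its zero set and $U(y)=\log|\tilde f(y)|^2-|y|^2$. Then $\|U(y)-U_R(y,\mathfrak s)\|_2\le C/R$ for $y\neq0$ and $R\ge1$.*

*Proof.* We have $\Delta U=4\pi(\mathfrak s-dz/\pi)$ and $\Delta\kappa_R=4\pi(\delta_0-\psi_R)$. Hence $U-U_R=\psi_R*U+\gamma$.

The mean of $U(y)+\gamma$ is $0$ for $f$, and is the integrable function $\log(1-e^{-|y|^2})$ for $f_0$. The variance of $U(y)$ is constant. For $|y|,|y'|\ge1$, the correlation coefficient of $\tilde f(y)$ and $\tilde f(y')$ has modulus at most $Ce^{-|y-y'|^2/4}$. By Gebelein's inequality this modulus also bounds the correlation of any functions of the two variables. So $\psi_R*U(y)+\gamma$ has mean and variance $O(R^{-2})$. ∎

We take $\varrho(y,\mathfrak s)=\pi^{-1}\exp(\limsup_mU_{2^m}(y,\mathfrak s))$ as the precise definition of $\varrho$. It commutes with translations. In both cases of the lemma it equals $\pi^{-1}e^{U(y)}$ for a.e. $y$, almost surely. In particular, a functional of $g$ that is invariant under $g\mapsto e^{i\theta}g$ is a function of the zeros.

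Let $\mathcal D_p$ consist of those $F\in\mathcal D_\circ$ whose derivatives of each order, including order zero, are bounded by a polynomial in $\mathfrak s(A)$ for some compact set $A$. By Jensen's formula, the number of zeros of $f$ or $g$ in a compact set has moments of all orders.

**Lemma 3.3.** *$\mathcal D_p$ is $\mathcal E_1$-dense in the initial domains of $\mathcal E^\mu$ and $\mathcal E^Y$.*

*Proof.* After a smooth truncation of its values, $F$ is bounded. Suppose it depends only on the points in a compact set $A$. Take $0\le\varphi\in C_0^\infty$ equal to $1$ on $A$, and $\eta\in C_0^\infty(\mathbb R)$ equal to $1$ near $0$. Put $\eta_m=\eta(\langle\varphi,\mathfrak s\rangle/m)$.

The number $\mathfrak s(A)$ is bounded on the support of $\eta_m$, so $F\eta_m\in\mathcal D_p$. Since $\sum_j|\nabla_j\eta_m|\le C\mathfrak s(\operatorname{supp}\varphi)/m$, we have $F\eta_m\to F$ in both norms. ∎

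Write $\partial_n=\partial/\partial\xi_n$ and $\bar\partial_n=\partial/\partial\bar\xi_n$. We call a functional $\Psi$ of $(\xi_n)_{n\ge1}$ *admissible* if it has the following two properties.

- For each $n$ and a.e. value of the other coordinates, $\Psi$ is smooth in $\xi_n$ near every point outside a countable set.
- For some $p>1$, we have $\|\Psi\|_p+\sum_n\sqrt n\,(\|\partial_n\Psi\|_p+\|\bar\partial_n\Psi\|_p)<\infty$.

We introduce the vector field

$$\mathcal A=\sum_{n\ge1}\sqrt{n+1}\,\big(\xi_{n+1}\partial_n-\bar\xi_n\bar\partial_{n+1}\big)$$

and its complex conjugate $\bar{\mathcal A}$. It describes the effect of adding a constant to $f_0$ and recentering at the displaced zero. We regard $F\in\mathcal D_p$ as the functional $F(\sum_j\delta_{z_j})$, and write $F_j=\partial F/\partial z_j$.

**Lemma 3.4.** (1) *For admissible $\Psi$,*

$$E\,\partial_n\Psi=E\,\bar\xi_n\Psi,\qquad E\,\bar\partial_n\Psi=E\,\xi_n\Psi,\qquad E\,\mathcal A\Psi=E\,\bar{\mathcal A}\Psi=0.\tag{3.2}$$

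(2) *Each $F\in\mathcal D_p$ is admissible and has moments of all orders. For $p<2$ we have $\|\partial_nF\|_p\le C^n/\sqrt{n!}$. Moreover,*

$$\partial_nF=-\sum_jF_j\frac{e_n(z_j)}{f_0'(z_j)},\qquad\mathcal AF=-\sum_jF_j+\xi_1\sum_j\frac{F_j}{f_0'(z_j)}.\tag{3.3}$$

*Proof.* Almost every horizontal or vertical line in the $\xi_n$-plane misses a given countable set. Gaussian integration by parts on these lines gives the first two identities in (3.2). By these identities every summand of $\mathcal A\Psi$ and $\bar{\mathcal A}\Psi$ has mean zero. This proves (1).

Fix all coordinates except $\xi_n$. A multiple zero $z\neq0$ occurs only when $\xi_n$ is a critical value of the meromorphic function $-(f_0-\xi_ne_n)/e_n$, and there are countably many such values. Simple zeros depend holomorphically on $\xi_n$, with derivative $-e_n(z_j)/f_0'(z_j)$. This gives the smoothness and the first formula in (3.3). By (3.1),

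$$E\sum_{|z_j|\le R}\frac{|e_n(z_j)|^2}{|f_0'(z_j)|^2}\le\frac{R^{2n}}{n!}.$$

The bound on $\partial_nF$ now follows from the inequalities of Schwarz and Hölder. The formula for $\mathcal AF$ follows from

$$\sum_{n\ge1}\sqrt{n+1}\,\xi_{n+1}e_n=f_0'-\xi_1,\qquad\sum_{n\ge1}\sqrt{n+1}\,\xi_ne_{n+1}=zf_0,$$

because $zf_0$ vanishes at each $z_j$. ∎

## 4 The equation of the tagged particles

In this section we prove Theorem 2.3. For $0<\varepsilon\le1$ let $q=1/(1+\varepsilon)$. Integration in polar coordinates gives

$$S_\varepsilon:=\frac1\pi\int\frac{|f_0(y)|^2e^{-(1+\varepsilon)|y|^2}}y\,dy=\sum_{n\ge1}\frac{q^{n+1}}{\sqrt{n+1}}\,\bar\xi_n\xi_{n+1}.\tag{4.1}$$

The products $\bar\xi_n\xi_{n+1}$ are orthogonal under $E_0$. Their squared norms are $2$ for $n=1$ and $1$ otherwise. Hence, for $\varepsilon\le\delta\le1$,

$$\|S_\varepsilon\|_0^2=\log(1/\varepsilon)+O(1),\qquad\|S_\varepsilon-S_\delta\|_0^2\le2\log(\delta/\varepsilon)+C.\tag{4.2}$$

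The next lemma is our substitute for a logarithmic derivative.

**Lemma 4.1.** *Let*

$$\beta_\varepsilon=\frac{(2-q)\xi_2}{\sqrt2\,\xi_1}+\frac{S_\varepsilon}q,\qquad W_j=\frac{g(qz_j)}{f_0'(z_j)}.$$

*Then $\|\beta_\varepsilon\|_0<\infty$ and $E_0\sum_j|W_j|^2\le4\varepsilon$. For $F\in\mathcal D_p$,*

$$E_0\sum_jF_j=E_0[\beta_\varepsilon F]+E_0\sum_jW_jF_j.\tag{4.3}$$

*Proof.* The first claim follows from (4.2) and $\|\xi_2/\xi_1\|_0=1$.

Let $\mathcal B=\sum_{n\ge1}q^n(n+1)^{-1/2}\xi_{n+1}\partial_n$. Since $\sum_{n\ge1}q^n(n+1)^{-1/2}\xi_{n+1}e_n(z)=g(qz)-\xi_1$, we obtain from (3.3)

$$(\mathcal A-\mathcal B)F=-\sum_jF_j+\sum_jW_jF_j.$$

We also have $(\mathcal A-\mathcal B)|\xi_1|^2=(2-q)\bar\xi_1\xi_2/\sqrt2$. By (3.2),

$$E[(\mathcal A-\mathcal B)(|\xi_1|^2F)]=-E_0[S_\varepsilon F]/q.$$

The product rule now gives (4.3).

To estimate $W$, put $t=|z|^2$ and condition on $g(z)=0$. The conditional variance of $\xi_1$ is $1-1/\Lambda(t)\le1-e^{-t}$. That of $g(qz)$ is

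$$\Lambda(q^2t)-\frac{\Lambda(qt)^2}{\Lambda(t)}=\frac{\Lambda(t)}{q^2}\operatorname{Var}(q^{\mathcal N}\mid\mathcal N\ge1)\le\frac{\Lambda(t)\operatorname{Var}(q^{\mathcal N})}{q^2(1-e^{-t})},$$

where $\mathcal N$ is a Poisson variable of mean $t$. Here

$$\operatorname{Var}(q^{\mathcal N})=e^{-(1-q^2)t}\big(1-e^{-(1-q)^2t}\big)\le(1-q)^2\,t\,e^{-(1-q)t}.$$

Centered complex Gaussian variables $A,B$ satisfy $E|AB|^2\le2E|A|^2E|B|^2$. Therefore (3.1) yields

$$E_0\sum_j|W_j|^2\le\frac{2(1-q)^2}{q^2}\int_0^\infty e^{-(1-q)t}dt=2\varepsilon(1+\varepsilon).\qquad∎$$

The integrand in (2.2) is $b_\varepsilon(Y^i_s)$, where

$$b_\varepsilon(\mathfrak s)=\sum_jK_\varepsilon(-s_j)-\int K_\varepsilon(-y)\,\varrho(y,\delta_0+\mathfrak s)\,dy.$$

**Lemma 4.2.** *We have*

$$\Big\|\sum_j\overline{K_\varepsilon(-z_j)}-\frac{\xi_2}{\sqrt2\,\xi_1}\Big\|_0\le C\sqrt\varepsilon.\tag{4.4}$$

*Consequently $\|\bar b_\varepsilon-\beta_\varepsilon\|_0\le C\sqrt\varepsilon$ and $\|\bar b_\varepsilon-S_\varepsilon\|_0\le C$.*

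*Proof.* Let $\varphi(y)=e^{-\varepsilon|y|^2}/y=-\overline{K_\varepsilon(-y)}$. In the sense of distributions,

$$\bar\partial\varphi=\pi\delta_0-\varepsilon e^{-\varepsilon|y|^2},\qquad\bar\partial\partial\log|g|^2=\pi\sum_j\delta_{z_j},$$

and $\log|g|^2$ is smooth near $0$. We integrate by parts twice. The Gaussian factor justifies this at infinity, and we get

$$\sum_j\varphi(z_j)=-\frac{g'(0)}{g(0)}+\frac{\varepsilon^2}\pi\int\bar y\,e^{-\varepsilon|y|^2}\log\frac{|g(y)|^2}{\Lambda(|y|^2)}\,dy.$$

The radial function $\log\Lambda(|y|^2)$ could be inserted because it contributes zero to the integral. The logarithm in the integrand has constant $L^4$-norm, so the last term has norm $O(\sqrt\varepsilon)$. Since $g'(0)/g(0)=\xi_2/(\sqrt2\xi_1)$, this proves (4.4).

The other claims follow from $\bar b_\varepsilon=-\sum_j\varphi(z_j)+S_\varepsilon$ and (4.2). ∎

From here to the end of Section 6 we use Theorem 2.2. We need three standard facts about the diffusion $\mathsf Z$ of any of our forms. See [4, Chapter 5], and [10, Chapter VI] for the passage to quasi-regular forms. Initial laws are absolutely continuous, and functions are taken quasi-continuous.

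**(F.1)** If $u$ is locally in the domain, then $u(\mathsf Z_t)-u(\mathsf Z_0)=M^u_t+N^u_t$ uniquely. Here $M^u$ is a continuous local martingale, and $N^u$ is continuous with zero quadratic variation. The bracket $\langle M^u\rangle$ is the time integral of twice the energy density of $u$.

**(F.2)** Let $u$ be in the domain and $a\in L^2$. Suppose $\mathcal E(u,v)=-(a,v)$ for all $v$ in the domain that vanish outside an open set $O$. Then $N^u_t=\int_0^ta(\mathsf Z_s)ds$ until the exit from $O$.

**(F.3)** Under a reversible probability measure, the mean of $\sup_{t\le T}|N^u_t|^2$ is at most $CT\mathcal E(u)$. This follows from the Lyons–Zheng decomposition and Doob's inequality.

Let $\mathbf Q$ be the path measure of $(X,Y)$ with initial measure $dx\times\mu_0$. It is invariant under time shifts, time reversal and translations of $X$. So it is the product of Lebesgue measure for $X_0$ and the $\mathbf P$-law of $(X-X_0,Y)$. It follows that under $\mathbf P$ the three processes

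$$(X_t-X_0,Y_t),\qquad(X_{s+t}-X_s,Y_{s+t}),\qquad(X_{T-t}-X_T,Y_{T-t})\tag{4.5}$$

have the same law on $0\le t\le T$. By Lemma 2.1 we have $\sum_i\mathrm P_\mu((X^i,Y^i)\in\cdot)=\mathbf Q/\pi$. Hence

$$\mathrm P_\mu((X^i,Y^i)\in\cdot)\ll\mathbf P.\tag{4.6}$$

Let $\mathcal D^Y$ be the domain of the closure of $\mathcal E^Y$. The $\mathbb C$-valued functional $\ell(F)=\frac12E_0[DF]$ is continuous on $\mathcal D^Y$. For $\lambda>0$ we define $\chi_\lambda$, with components in $\mathcal D^Y$, by

$$\mathcal E^Y_\lambda(\chi_\lambda,F)=\ell(F)\qquad(F\in\mathcal D^Y).\tag{4.7}$$

**Lemma 4.3.** *Let $X_t-X_0=B_t+N_t$ be the decomposition (F.1) of the function $x$ under $\mathbf P$. Then $B$ is a standard planar Brownian motion, and*

$$N_t+N^{\chi_\lambda}_t=\lambda\int_0^t\chi_\lambda(Y_s)\,ds,\tag{4.8}$$

$$\mathbf E\sup_{t\le T}\Big|N_t-\int_0^tb_\varepsilon(Y_s)\,ds\Big|^2\le C\varepsilon(T+T^2).\tag{4.9}$$

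*Proof.* The claim about $B$ follows from (F.1) and Lévy's theorem.

Products $\varphi(x)\chi_\lambda$ with $\varphi\in C_0^\infty$ belong to the closed domain of $\mathcal E^{XY}$, so $x+\chi_\lambda$ is locally in it. The process $Y$ is Markov in the filtration of $(X,Y)$. By uniqueness, $N^{\chi_\lambda}$ is therefore the same for the two forms.

For $v$ in the initial domain of $\mathcal E^{XY}$, put $\hat v=\int v(x,\cdot)dx$. Since $\int\nabla_xv\,dx=0$,

$$\mathcal E^{XY}(x+\chi_\lambda,v)=-\ell(\hat v)+\mathcal E^Y(\chi_\lambda,\hat v)=-\lambda\int\chi_\lambda v\,dx\,d\mu_0.$$

We cut off $x+\chi_\lambda$ outside $\{|x|<2R\}$, apply (F.2) with $O=\{|x|<R\}$, and let $R\to\infty$. This gives (4.8).

For $F\in\mathcal D_p$, the number $\ell(F)$ is the complex conjugate of $E_0\sum_jF_j$. So Lemmas 3.3, 4.1 and 4.2 give

$$|\ell(F)-E_0[b_\varepsilon F]|\le C\sqrt\varepsilon\,\mathcal E_1^Y(F)^{1/2}\qquad(F\in\mathcal D^Y).$$

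Let $G_1$ be the resolvent of $Y$ and put $\zeta=\chi_1-G_1b_\varepsilon$. The last inequality says that $\mathcal E^Y_1(\zeta)\le C\varepsilon$. By (4.8) and (F.2),

$$N_t-\int_0^tb_\varepsilon(Y_s)\,ds=\int_0^t\zeta(Y_s)\,ds-N^\zeta_t.$$

Now (4.9) follows from (F.3) and the stationarity of $Y$. ∎

*Proof of Theorem 2.3.* By (4.6) and Lemma 4.3, the limit (2.2) exists and $B^i=X^i-X^i_0-N^i$ is a Brownian motion in the filtration of $(X^i,Y^i)$. This is the filtration of $\mathfrak X$, because the labels are carried along the paths.

For $i\ne j$, apply (F.1) to the coordinates $x_1,x_2$ of the $2$-labeled diffusion in Lemma 2.1 (2). By uniqueness the martingale parts are $B^i$ and $B^j$. The mutual energy density of $x_1$ and $x_2$ is zero, so the cross brackets vanish. Lévy's theorem gives the independence.

It remains to study $N^i-N^j$. By (4.4), the sum over particles in (2.2) converges in $L^1([0,T],ds)$, in probability. Since $K_\varepsilon$ is odd, the other term is $J_\varepsilon(X^i_s,\mathfrak X_s)$, where

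$$J_\varepsilon(x,\mathfrak s)=-\int K_\varepsilon(x-y)\big(\varrho(y,\mathfrak s)-\pi^{-1}\big)dy.$$

We claim that for each $R\ge1$, the function $J_\varepsilon(x,\cdot)-J_\varepsilon(0,\cdot)$ converges in $L^2(\mu;C(\{|x|\le R\}))$.

For the part $|y|\le2R$ of the integral, this follows from $|K_\varepsilon(x)-K_0(x)|\le\varepsilon|x|$ and $\sup_{|y|\le2R}\varrho\in L^2(\mu)$.

For $|y|>2R$, the kernel $K_\varepsilon(x-y)-K_\varepsilon(-y)$ and its $x$-derivatives up to order two converge pointwise and are bounded by $C_R|y|^{-2}$. So they converge in $L^2(dy)$. The covariance of $\varrho$ is $\pi^{-2}e^{-|y-y'|^2}$, which is a bounded kernel on $L^2(dy)$. Hence this part converges in $L^2(\mu;H^2(\{|x|<R\}))$, and Sobolev's embedding proves the claim.

Since $\mathfrak X$ is stationary and the paths are locally bounded, the difference of the integrands of $N^i$ and $N^j$ converges in $L^1([0,T],ds)$, in probability. Thus $N^i-N^j$ is absolutely continuous. ∎

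## 5 Tagged particles at small times

We show that $S_\delta(Y_s)$ hardly moves during a time slightly shorter than $\delta$. For this we approximate $S_\delta$ by a local function.

**Lemma 5.1.** *Let $0<\delta<1/4$ and $L=\log(1/\delta)$. There is a bounded local smooth complex function $h$ such that*

$$\|S_\delta-h\|_0\le C,\qquad\mathcal E^Y(h)\le C\delta^{-1}L^7.$$

*Proof.* Put $M=L^2$ and $R=\delta^{-2}$. Take a smooth function $\Theta$ with $0\le\Theta'\le1$ that is the identity on $[0,M]$ and constant on $[2M,\infty)$. Then $u\mapsto\Theta(e^u)$ is bounded by $2M$ and is $2M$-Lipschitz.

Take a smooth cutoff $\theta$ equal to $1$ on $\{2\le|y|\le1/\delta\}$, supported in $\{1\le|y|\le2/\delta\}$, with $|\nabla\theta|\le C/|y|$. We set

$$w(y)=\frac{\theta(y)e^{-\delta|y|^2}}{\pi y},\qquad h(\mathfrak s)=\int w(y)\,\Theta\big(e^{U_R(y,\delta_0+\mathfrak s)}\big)dy.$$

Since $e^{\kappa_R}$ is smooth and equals $1$ outside a disc, $h$ is local and smooth.

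Let $U$ be as in Lemma 3.2 for $f_0$. Under $E$, the variable $e^{U(y)}$ is exponential with mean at most $1$. Hence $\|S_\delta-\int we^Udy\|_0\le C$ and $\|e^U-\Theta(e^U)\|_4\le Ce^{-M/4}$. By Lemma 3.2,

$$\|\Theta(e^U)-\Theta(e^{U_R})\|_4\le2M\|U-U_R\|_2^{1/2}\le CM\delta.$$

Together with $\int|w|\,dy\le C\delta^{-1/2}$, these estimates give the first bound.

Next, $\nabla_jh=0$ for $|s_j|>2R$, and

$$|\nabla_jh|\le CM\int\frac{|w(y)|}{|y-s_j|}\,dy\le\frac{CML}{1+\sqrt\delta\,|s_j|}.$$

For $|s_j|>\delta^{-1/2}$, the last inequality is obtained by splitting the integral at $|y-s_j|=|s_j|/2$. The intensity of $\mu_0$ is bounded by (2.1). Therefore

$$E_0\sum_j|\nabla_jh|^2\le CM^2L^3\delta^{-1}.$$

Finally, $DU_R=-\nabla_yU_R+\nabla\kappa_R(y)$. Integrating by parts in $y$, we get

$$|Dh|\le CM\int\Big(|\nabla w|+\frac{|w|}{|y|}\Big)dy\le CML.$$

This proves the second bound. ∎

*Proof of Theorem 2.4.* For small $t$ put $\delta=t\log^7(1/t)$, and take $h$ from Lemma 5.1. Then $t\mathcal E^Y(h)\le C$. So for $s\le t$,

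$$\mathbf E|h(Y_s)-h(Y_0)|^2\le2s\,\mathcal E^Y(h)\le C.$$

By Lemma 4.2, (4.2) and Lemma 5.1, we have $\|\bar b_t-h\|_0^2\le C\log\log(1/t)$. Using (4.9) with $\varepsilon=T=t$, we obtain

$$\mathbf E\big|\bar N_t-tS_\delta(Y_0)\big|^2\le Ct^2\log\log(1/t).\tag{5.1}$$

Write $S_\delta=\sum_na_n\bar\xi_n\xi_{n+1}$ as in (4.1). Given $\xi_1,\dots,\xi_n$, the $n$-th term is a centered complex Gaussian variable of variance $a_n^2|\xi_n|^2$. Moreover $\sum a_n^2\sim\log(1/\delta)\sim\log(1/t)$ and $\sum a_n^4\le C$. By the martingale central limit theorem, $S_\delta/\sqrt{\log(1/t)}$ converges under $E_0$ to a standard complex Gaussian variable. With (5.1) this proves the convergence in law. With (4.2) it also gives $\mathbf E|N_t|^2\sim t^2\log(1/t)$.

By (4.9), time reversal on $[0,t]$ preserves $N_t$, whereas it changes the sign of $X_t-X_0$. So these variables are orthogonal by (4.5). Hence

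$$2t=\mathbf E|B_t|^2=\mathbf E|X_t-X_0|^2+\mathbf E|N_t|^2,$$

which proves (2.4).

By (1), $|N_t|/t\to\infty$ in probability. So $N$ almost surely has no finite right derivative at $0$. By (4.5) and Fubini's theorem, $N$ is almost surely non-differentiable at almost every time. A function of finite variation is differentiable almost everywhere, so $N$ has infinite variation on every interval. By (4.6) the same holds for each $N^i$.

For $\mu$-a.e. $\mathfrak s$, the process $B^i$ is a Brownian motion under $\mathrm P_{\mathfrak s}$, and $N^i$ has zero quadratic variation along a fixed subsequence of the uniform partitions. If $X^i$ were a semimartingale, then $N^i$ would be a continuous semimartingale with zero bracket. It would then have finite variation, a contradiction. ∎

## 6 Positivity of the self-diffusion constant

For real $F\in\mathcal D^Y$ we set

$$Q(F)=E_0\Big[|1-DF|^2+\sum_j|\nabla_jF|^2\Big]=1-4\operatorname{Re}\ell(F)+2\mathcal E^Y(F),\qquad\sigma^2=\inf_FQ(F).\tag{6.1}$$

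By Lemma 3.3 the infimum may be taken over $\mathcal D_p$.

We first explain the construction. The position $x$ of the tagged zero, regarded as a Hamiltonian on the Gaussian space, generates a divergence-free field that moves $x$ in a fixed direction. The energy of this field diverges logarithmically at double zeros. We therefore replace $x$ by $x+\Phi$, which is close to the midpoint when a second zero approaches $x$. We take

$$\Phi=-\frac{\xi_1\bar\xi_2|\xi_2|^2}{\sqrt2\,r^4},\qquad r=\big(|\xi_1|^2+|\xi_2|^4\big)^{1/4},\qquad\omega=\frac{1+|\xi_1|+|\xi_3|}{r^2}.$$

The variables $|\xi_1|^2$ and $|\xi_2|^2$ are independent exponentials, and $(a+b^2)^{-1}$ is integrable on $(0,1)^2$. Hence $E\omega^2<\infty$.

**Lemma 6.1.** *We have*

$$|1+\mathcal A\Phi|+|\bar{\mathcal A}\Phi|\le C|\xi_1|\omega,\qquad|\partial_1\Phi|+|\bar\partial_1\Phi|\le C/r,\qquad|\partial_2\Phi|+|\bar\partial_2\Phi|\le C.\tag{6.2}$$

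*For every $F\in\mathcal D_p$,*

$$E\Big[(1+\mathcal A\Phi)\big(\tfrac12+\bar{\mathcal A}F\big)-\bar{\mathcal A}\Phi\,\big(\tfrac12+\mathcal AF\big)+|\xi_1|^2\sum_{n=1}^2\big(\partial_n\Phi\,\bar\partial_nF-\bar\partial_n\Phi\,\partial_nF\big)\Big]=\frac12.\tag{6.3}$$

*Proof.* The function $\Phi$ is smooth on $\mathbb C^2\setminus\{0\}$ and homogeneous of degree one under $(\xi_1,\xi_2)\mapsto(\lambda^2\xi_1,\lambda\xi_2)$, $\lambda>0$. This gives the last two bounds in (6.2). We have

$$\begin{aligned}
\mathcal A\Phi&=\sqrt2\,\xi_2\partial_1\Phi+\sqrt3\,\xi_3\partial_2\Phi-\sqrt2\,\bar\xi_1\bar\partial_2\Phi,\\
\bar{\mathcal A}\Phi&=\sqrt2\,\bar\xi_2\bar\partial_1\Phi+\sqrt3\,\bar\xi_3\bar\partial_2\Phi-\sqrt2\,\xi_1\partial_2\Phi.
\end{aligned}$$

The four functions $1+\sqrt2\xi_2\partial_1\Phi$, $\bar\xi_2\bar\partial_1\Phi$, $\partial_2\Phi$ and $\bar\partial_2\Phi$ are smooth off the origin and homogeneous of degree zero. They vanish on $\{\xi_1=0\}$. Hence they are bounded by $C|\xi_1|/r^2$, and the first bound follows.

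By homogeneity and $|\xi_1|\le r^2$, the functions $\Phi$, $\mathcal A\Phi$, $\bar{\mathcal A}\Phi$, $|\xi_1|^2\partial_n\Phi$ and $|\xi_1|^2\bar\partial_n\Phi$ are bounded by a polynomial in $|\xi_1|,|\xi_2|,|\xi_3|$. Their first derivatives are bounded by such a polynomial times $r^{-2}$, and $r^{-2}\in L^2$. By Lemma 3.4, these functions and their products with $F$ are admissible.

By (3.2) the terms $\bar{\mathcal A}F$, $\mathcal A\Phi$ and $\bar{\mathcal A}\Phi$ have mean zero. It remains to show that the terms of (6.3) that are bilinear in $\Phi$ and $F$ cancel.

Put $\mathcal R_n=\xi_n\partial_n-\bar\xi_n\bar\partial_n$ and $\mathcal R=\sum_n\mathcal R_n$. A common rotation of $\xi_1$ and $\xi_2$ preserves $\Phi$, so $\mathcal R\Phi=0$. We have

$$\mathcal A\xi_n=\sqrt{n+1}\,\xi_{n+1},\qquad\bar{\mathcal A}\xi_{n+1}=-\sqrt{n+1}\,\xi_n\quad(n\ge1),\qquad\bar{\mathcal A}\xi_1=0.$$

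From these identities and their conjugates, $\bar{\mathcal A}\mathcal A-\mathcal A\bar{\mathcal A}=-\mathcal R-\mathcal R_1$. So (3.2) gives

$$E\big[\mathcal A\Phi\,\bar{\mathcal A}F-\bar{\mathcal A}\Phi\,\mathcal AF\big]=E[F\,\mathcal R_1\Phi].$$

By (3.2) again, the mean of the last term in (6.3) is

$$E\Big[F\sum_n\Big\{(\xi_n-\bar\partial_n)(|\xi_1|^2\partial_n\Phi)-(\bar\xi_n-\partial_n)(|\xi_1|^2\bar\partial_n\Phi)\Big\}\Big]=E\big[F\,(|\xi_1|^2\mathcal R\Phi-\mathcal R_1\Phi)\big].$$

The two contributions sum to zero. ∎

**Lemma 6.2.** $0<\sigma^2<1$.

*Proof.* Let $F\in\mathcal D_p$. By (3.3),

$$\big|\tfrac12+\mathcal AF\big|=\big|\tfrac12+\bar{\mathcal A}F\big|\le\tfrac12|1-DF|+\tfrac12|\xi_1|\sum_j\frac{|\nabla_jF|}{|f_0'(z_j)|}.$$

Put $V(z)=\omega+|z|/r+|z|^2$. From (6.2), (6.3), (3.3) and Schwarz's inequality,

$$\frac12\le CE\Big[|\xi_1|\,\omega\,|1-DF|+|\xi_1|^2\sum_j\frac{|\nabla_jF|\,V(z_j)}{|f_0'(z_j)|}\Big]\le C\,Q(F)^{1/2}\,(E\omega^2+I)^{1/2}.$$

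Here $C$ does not depend on $F$, and by (3.1),

$$I=\int E\big[|\xi_1|^2V(z)^2\mid g(z)=0\big]\frac{dz}{\pi(e^{|z|^2}-1)}.$$

We show that $I<\infty$. Since $|\xi_1|\le r^2$,

$$|\xi_1|V(z)\le(1+|\xi_1|+|\xi_3|)\frac{|\xi_1|}{r^2}+|\xi_1|^{1/2}|z|+|\xi_1||z|^2.$$

Given $g(z)=0$, each $\xi_n$ is a centered complex Gaussian variable of variance at most one. So the region $|z|\ge1$ contributes a finite amount, and so do the last two terms on $|z|\le1$.

For the first term on $|z|\le1$, we use

$$\big(|\xi_1|/r^2\big)^2\le\big(|\xi_1|/r^2\big)^{1/4}\le|\xi_1|^{1/4}|\xi_2|^{-1/2}.$$

The conditional variance of $\xi_1$ is at most $|z|^2$. That of $\xi_2$ is $1-|z|^2/(2\Lambda(|z|^2))\ge1/2$. By Hölder's inequality with exponents $4,4,2$, the conditional mean square of the first term is at most $C|z|^{1/4}$. This is integrable against $|z|^{-2}dz$ near $0$. Thus $I<\infty$ and $\sigma^2>0$.

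If $\sigma^2=1$, then $\ell=0$ by (6.1) and rotation invariance. Then $N=0$ by (4.7) and (4.8), contrary to Theorem 2.4. ∎

*Proof of Theorem 2.5.* We follow the method of [8] in the form given in [13].

By (4.7), $\operatorname{Re}\chi_\lambda$ minimizes $Q(F)+2\lambda\|F\|_0^2$, and the minimum tends to $\sigma^2$ as $\lambda\to0$. By rotation invariance the corresponding statement holds for the component of $\chi_\lambda$ in every direction. Hence $\lambda\|\chi_\lambda\|_0^2\to0$. By the parallelogram law, $\mathcal E^Y(\chi_\lambda-\chi_{\lambda'})\to0$ as $\lambda,\lambda'\to0$.

It follows that the martingales $Z^\lambda=M^{x+\chi_\lambda}$ converge in $L^2(\mathbf P)$ to a continuous martingale $Z$. Its bracket is $\int_0^ta(Y_s)ds$, where $a$ is an integrable matrix function with $E_0a=\sigma^2\mathrm{Id}$. Since $Y$ is ergodic, the martingale invariance principle shows that $\epsilon Z_{\cdot/\epsilon^2}$ converges in law to $\sigma B$, for a.e. starting point.

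By (4.8),

$$X_t-X_0-Z_t=Z^\lambda_t-Z_t+\lambda\int_0^t\chi_\lambda(Y_s)\,ds-\chi_\lambda(Y_t)+\chi_\lambda(Y_0).$$

With $\lambda=1/t$, the right side is $o(\sqrt t)$ in $L^2(\mathbf P)$ as $t\to\infty$.

By (4.5) and (4.9), the process $\hat B_t=X_{T-t}-X_T-(N_T-N_{T-t})$ is a Brownian motion on $[0,T]$, and

$$X_t-X_0=\tfrac12\big(B_t-\hat B_T+\hat B_{T-t}\big).$$

So the rescaled paths of $X$ are tight, and therefore so are those of $X-Z$. It follows that $\epsilon(X-Z)_{\cdot/\epsilon^2}\to0$ locally uniformly in $\mathbf P$-probability. By (4.6) the same holds for each labeled particle under $\mathrm P_\mu$. Conditioning on the initial configuration and using Lemma 6.2 completes the proof. ∎

## 7 Closability: Proof of Theorem 2.2

We use the elementary bound $|\nabla\varphi|^2\le C\varphi$ for $0\le\varphi\in C_0^\infty$. It shows that a function

$$v(x,\mathfrak s)=\varphi(x)\,\eta(\langle\varphi_1,\mathfrak s\rangle,\dots,\langle\varphi_l,\mathfrak s\rangle),\qquad\varphi,\eta,\varphi_i\in C_0^\infty,\quad\varphi_i\ge0,\tag{7.1}$$

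is bounded together with $|\nabla_xv|^2+\sum_j|\nabla_jv|^2$.

**Lemma 7.1.** *(M.1.0) holds.*

*Proof.* By Lemma 3.3 it suffices to consider an $\mathcal E^\mu$-Cauchy sequence $F_n\in\mathcal D_p$ with $F_n\to0$ in $L^2(\mu)$. Put $\tilde F_n(x,\mathfrak s)=F_n(\delta_x+\mathfrak s)$. The complex derivatives $\partial_x\tilde F_n$ converge in $L^2(\nu^1)$ to some $G$. We must show that $G=0$.

Take $v$ as in (7.1), with $\varphi_1=1$ on the support of $\varphi$, and put $u=v\tilde F_n$. We apply (4.3) to the function $\int u(x,\vartheta_{-x}\mathfrak s)dx$, which lies in $\mathcal D_p$. The total $x$-derivative of its integrand integrates to zero, so we get

$$\int\Big\{\partial_xu+\beta_\varepsilon u+\sum_jW_j\frac{\partial u}{\partial s_j}\Big\}d\nu^1=0.$$

Here $\beta_\varepsilon$ and $W$ are evaluated at $\vartheta_x\mathfrak s$.

On the support of $v$, the number of particles in $\operatorname{supp}\varphi$ is bounded. So the restriction of $\nu^1$ to this support has image at most $C\mu$ under $(x,\mathfrak s)\mapsto\delta_x+\mathfrak s$. For fixed $\varepsilon$, the terms in which $\tilde F_n$ is not differentiated therefore tend to zero. Lemma 4.1 then gives

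$$\Big|\int vG\,d\nu^1\Big|\le C_v\sqrt\varepsilon\,\sup_n\mathcal E^\mu(F_n)^{1/2}.$$

Let $\varepsilon\to0$. A monotone class argument in $v$ gives $G=0$. ∎

The next argument is a local version of the transfer between labeled and unlabeled spaces in [15, Sections 3 and 4].

**Lemma 7.2.** *(M.1.$k$) holds for all $k\ge1$.*

*Proof.* Suppose that $u_n\to0$ in $L^2(\nu^k)$ and that the full gradients of $u_n$ converge in $L^2(\nu^k)$ to $G$. Take disjoint open discs $A_1,\dots,A_k$. Let $v=\varphi(x)\eta(\langle\varphi_1,\mathfrak s\rangle)$ be as in (7.1), where

- $\varphi$ is supported in $A_1\times\dots\times A_k$;
- $\varphi_1=1$ on $\bigcup_iA_i$;
- $\eta$ is supported in $(-1,1)$, and $\eta(0)=1$.

Define

$$F_n(\mathfrak s)=\sum_{x_1,\dots,x_k}(vu_n)\Big(x,\mathfrak s-\sum_i\delta_{x_i}\Big).$$

This function is local and smooth. A summand or its gradient can be non-zero only if $x_i$ is the only particle in $A_i$ for every $i$. So at most one summand contributes, and the map $vu_n\mapsto F_n$ preserves both the $L^2$-norm and the energy, also for differences.

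We have $vu_n\to0$, and the gradients of $vu_n$ converge to $vG$. Lemma 7.1 gives $vG=0$. Since $\mu$ is simple, countably many sets $\{v\ne0\}$ cover $\nu^k$-almost every point. Thus $G=0$. ∎

**Lemma 7.3.** *(M.3) holds.*

*Proof.* If $F\in\mathcal D_\circ$ and $F\ge1$ on a set, then that set has capacity at most $4\mathcal E^\mu_1(F)$.

Let $0\le\varphi\in C_0^\infty$ equal $1$ on a disc centered at $0$, and put

$$F_\delta=\sum_{i\ne j}\varphi(s_i)\,\varphi(s_j)\,\varphi\big((s_i-s_j)/\delta\big).$$

Then $F_\delta\ge1$ whenever the disc contains a multiple point. By (2.1), we have $\int F_\delta^2d\mu\le C\delta^4$ and $\mathcal E^\mu(F_\delta)\le C\delta^2$. So the configurations with a multiple point have capacity zero.

Next take $\eta\in C_0^\infty(\mathbb R)$ with $\eta(0)=1$. The function $\eta(\langle\varphi(\cdot/R),\mathfrak s\rangle)$ equals $1$ at the empty configuration. It tends to zero in $L^2(\mu)$ as $R\to\infty$, and its energy is $O(R^{-2})$. ∎

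*Proof of Theorem 2.2.* By Lemmas 7.1–7.3 only the ergodicity remains. It suffices to show that functions of zero energy are constant.

Let $F\in\mathcal D^Y$ satisfy $\mathcal E^Y(F)=0$, and take $F^{(m)}\in\mathcal D_p$ converging to $F$ in $\mathcal E_1^Y$-norm. By (3.3), (3.1) and Schwarz's inequality, for each $n\ge1$,

$$E\big[|\xi_1|\,|\partial_nF^{(m)}|\big]\le C\,\mathcal E^Y(F^{(m)})^{1/2}\Big(\int\frac{|e_n(z)|^2}{e^{|z|^2}-1}\,dz\Big)^{1/2}\longrightarrow0.$$

Pass to a subsequence. For a.e. value of the other coordinates, the functions $\xi_n\mapsto F^{(m)}$ then converge to $F$ in $W^{1,1}_{\mathrm{loc}}(\mathbb C\setminus\{0\})$, and their gradients tend to zero. So $F$ does not depend on $\xi_n$. This holds for every $n$, and Kolmogorov's zero-one law shows that $F$ is constant.

For $\mathcal E^\mu$ we argue in the same way with $f$ in place of $f_0$, with $n\ge0$, and without the weight $|\xi_1|$. In that case the Kac–Rice formula gives

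$$E\sum_{f(z)=0}\frac{|e_n(z)|^2}{|f'(z)|^2}=\frac1\pi\int|e_n(z)|^2e^{-|z|^2}dz=1.\qquad∎$$
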